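\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\UD}{\mathbb D}
\newcommand{\UH}{\mathbb H}
\newcommand{\UC}{\mathbb T}
\newcommand{\clS}{\mathcal S}
\newcommand{\Av}{\mathsf M}
\newcommand{\Po}{\mathsf P}
\newcommand{\Tent}{\mathsf T}
\newcommand{\id}{\mathsf{id}}
\renewcommand{\Re}{\operatorname{\mathsf{Re}}}
\renewcommand{\Im}{\operatorname{\mathsf{Im}}}
\newcommand{\Step}[2]{\medskip\noindent{\bf Step~#1.} {\it #2}}

\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

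\begin{document}

\title{The converse of Becker's theorem on Loewner chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Becker from 1972, a Loewner chain whose Herglotz function takes
values in a compact subset of the right half-plane consists of quasiconformally
extendible functions. We prove the converse: every normalized univalent
function in the unit disk with a $K$-quasiconformal extension to $\C$ is the
initial element of such a chain, and the resulting Becker extension has
dilatation at most $e^{C\sqrt K}$. This bound is sharp up to the value of the
absolute constant~$C$. Two problems of Gumenyuk and Hotta are thereby solved;
existence of a Becker extension was previously known for $K<2$. We also obtain
the corresponding statements for decreasing and for chordal Loewner chains.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

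\subsection{Loewner chains and quasiconformal extensions}
Let $\clS$ be the class of univalent functions $f(z)=z+a_2z^2+\ldots$ in the
unit disk $\UD$. The parametric method of Loewner~\cite{Loewner},
Kufarev~\cite{Kufarev} and Pommerenke~\cite[Chapter~6]{Pom} describes this class
by means of a differential equation. A {\it classical Loewner chain} is a family
$(f_t)_{t\ge0}$ such that $e^{-t}f_t\in\clS$ and the domains $f_t(\UD)$ increase
with~$t$. Any such family satisfies the Loewner\,--\,Kufarev PDE
\begin{equation}\label{EQ_LK}
\frac{\partial f_t(z)}{\partial t}=zf_t'(z)\,p(z,t),\qquad z\in\UD,\ \text{a.e. }t\ge0,
\end{equation}
where $p$ is a {\it classical Herglotz function}: it is measurable in $t$ and
holomorphic in $z$, with $\Re p>0$ and $p(0,t)=1$. Every classical Herglotz
function arises from exactly one classical Loewner chain, and every $f\in\clS$
is the initial element of some chain.

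A central question of the theory is how analytic properties of the control $p$
correspond to geometric properties of the domains it generates. For $K\ge1$
denote by $\clS(K)$ the class of all $f\in\clS$ that extend to a $K$-q.c.
automorphism of $\C$, that is, to a quasiconformal homeomorphism of $\C$ onto
itself with maximal dilatation at most $K$. For $Q\ge1$ let
$$
U(Q):=\Big\{w\in\C:\ \Big|\frac{w-1}{w+1}\Big|\le\frac{Q-1}{Q+1}\Big\}
$$
be the closed disk with diameter $[1/Q,Q]$. These disks exhaust the right
half-plane.

\begin{result}[Becker \cite{Becker72}]\label{TH_Becker}
Let $(f_t)$ be a classical Loewner chain whose Herglotz function satisfies
\begin{equation}\label{EQ_Becker}
p(\UD,t)\subset U(Q)\quad\text{for a.e. }t\ge0.
\end{equation}
Then each $f_t$ extends continuously to $\overline\UD$, and the formula
$e^{t+i\vartheta}\mapsto f_t(e^{i\vartheta})$ extends $f_0$ to a $Q$-q.c.
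automorphism of $\C$.
\end{result}

This extension is called a {\it Becker extension}. We denote by $\clS^B(Q)$ the
class of initial elements of the chains satisfying~\eqref{EQ_Becker}, so that
$\clS^B(Q)\subset\clS(Q)$. Most of the classical sufficient conditions for
q.c. extendibility follow from Theorem~\ref{TH_Becker}, see~\cite{Becker80}.

Becker's condition is not tied to the increasing radial setting. It remains
sufficient for chordal Loewner chains~\cite{GH17} and, more generally, in the
framework of~\cite{BCM,CDG10}, see~\cite{GP}. By the local duality of Contreras,
D\'\i az-Madrigal and Gumenyuk~\cite{CDG}, it also carries over to decreasing
Loewner chains.

\subsection{The converse problem}
Gumenyuk and Prause~\cite{GP} showed that the inclusion
$\clS^B(Q)\subset\clS(Q)$ is in general proper. This leaves the possibility that
Becker's construction reaches every q.c. extendible function if one allows a
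larger dilatation. Gumenyuk and Hotta~\cite[Problems~1 and~2]{GH20} put it in
the form of two questions.
\begin{itemize}
\item[(P1)] Is it true that for each $K$ there is $Q$ with $\clS(K)\subset\clS^B(Q)$?
\item[(P2)] Is it true at least that each $f\in\clS(K)$ lies in $\clS^B(Q)$ for
some $Q$ depending on $f$?
\end{itemize}
Becker's univalence criterion answers (P1) when $k:=(K-1)/(K+1)<1/6$, and this
range was slightly enlarged in~\cite{GH20}. The strongest result known to us was
obtained by modifying the Ahlfors\,--\,Weill extension and covers $k<1/3$.

\begin{result}[Gumenyuk {\cite[Theorem~1]{Gum}}]\label{TH_Gum}
For each $K<2$ there exists $Q$ such that $\clS(K)\subset\clS^B(Q)$.
\end{result}

In~\cite{Gum} a positive answer to (P1) for all $K$ is described as an optimistic
conjecture, and it is considered possible that $K=2$ is the true threshold. For
large $K$ even (P2) has been open. There are two obvious candidates for the
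curves $\partial f_t(\UD)$: the images of concentric circles under a given q.c.
extension, and their images under the exterior Riemann map. Both fail in
general~\cite[Proposition~5.2]{GH20}.

\subsection{Aim of the paper and main results}
Our aim is to answer both questions in the affirmative for every $K$, and to
find the order of growth of $Q$.

\begin{theorem}\label{TH_main}
There is an absolute constant $C_*$ such that
$$
\clS(K)\subset\clS^B\big(e^{C_*\sqrt K}\big)\qquad\text{for all }K\ge1.
$$
Moreover, the corresponding Loewner chain starting from $f\in\clS(K)$ can be
chosen so that $\partial f_t(\UD)$ is a $C^\infty$-smooth Jordan curve for each
$t>0$ and $\bigcap_{t>0}\overline{f_t(\UD)}=\overline{f(\UD)}$.
\end{theorem}

A function $f\in\clS$ belongs to some $\clS(K)$ exactly when $f(\UD)$ is a bounded
quasidisk. Hence Theorems~\ref{TH_Becker} and~\ref{TH_main} characterize
quasidisks in terms of the Loewner\,--\,Kufarev equation.

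\begin{corollary}
A function $f\in\clS$ maps $\UD$ onto a bounded quasidisk if and only if it is
generated by a classical Herglotz function with values in a compact subset of the
right half-plane.
\end{corollary}

Both the exponential and the square root in Theorem~\ref{TH_main} are in the
nature of the problem.

\begin{theorem}\label{TH_sharp}
There is an absolute constant $c_*>0$ such that $\clS(K)\subset\clS^B(Q)$ implies
$Q\ge c_*e^{c_*\sqrt K}$.
\end{theorem}

\begin{remark}
Thus, if $Q(K)$ is the infimum of all $Q$ with $\clS(K)\subset\clS^B(Q)$, then
$\log Q(K)$ is comparable to $\sqrt K$ as $K\to+\infty$. We do not determine the
best constants.
\end{remark}

We turn to the decreasing setting. By~\cite{CDG}, for each classical Herglotz
function $p$ the problem
\begin{equation}\label{EQ_dec}
\frac{\partial f_t(z)}{\partial t}=-zf_t'(z)\,p(z,t),\qquad f_0=\id_\UD,
\end{equation}
has a unique solution, which is a {\it decreasing Loewner chain}: the $f_t$ are
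univalent self-maps of $\UD$ with decreasing images. The next theorem identifies
the maps that can be reached with controls subject to Becker's condition.

\begin{theorem}\label{TH_dec}
Let $\varphi:\UD\to\UD$ be univalent, with $\varphi(0)=0$ and $\varphi'(0)=e^{-T}$,
$T>0$. Then the following conditions are equivalent:
\begin{itemize}
\item[(i)] $\varphi(\UD)$ is a quasidisk whose closure lies in $\UD$;
\item[(ii)] $\varphi=f_T$, where $(f_t)$ solves~\eqref{EQ_dec} for a classical
Herglotz function satisfying~\eqref{EQ_Becker} with some $Q\ge1$.
\end{itemize}
\end{theorem}

Finally, we obtain the converse of the chordal version of Becker's
theorem~\cite[Theorem~1.1]{GH17}. We state it in the upper half-plane $\UH$.

\begin{theorem}\label{TH_chordal}
Let $f:\UH\to\C$ be a holomorphic function that extends to a $K$-q.c.
automorphism of $\C$. Then there is a family $(f_t)_{t\ge0}$ of univalent
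functions in $\UH$ with increasing images, locally Lipschitz in $(z,t)$, such that
$f_0=f$ and, for a.e. $t\ge0$,
$$
\frac{\partial f_t(z)}{\partial t}=-if_t'(z)\,p(z,t),\qquad
p(\UH,t)\subset U\big(e^{C_*\sqrt K}\big).
$$
\end{theorem}

Let us describe the proof of Theorem~\ref{TH_main}. As in~\cite{Gum}, we
construct a smooth family of curves, find $\Re p$ from Hadamard's variational
formula, and recover $\Im p$ as the conjugate function. By Hadamard's formula,
$\Re p$ is the normal velocity of the curve times the gradient of the Green
function. The difficulty lies at $t\to0^+$. Harmonic measure on a quasicircle can
be very irregular, and it depends non-locally on the curve being constructed.
Besides, two-sided bounds for $\Re p$ and smoothness on the natural scale $t$ only
give $\Im p=O(\log(1/t))$.

We surround $f(\UD)$ by a layer whose thickness, measured in units of interior
harmonic measure, is a function $s$ on the unit circle. The key estimate,
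Proposition~\ref{PR_Green}, says that if $s$ varies slowly enough, then the Green
function in the middle of the layer is comparable to $s$, with constants that
{\it do not depend on the a priori bounds for $s/t$}. This leaves us free to
choose $\partial s/\partial t$. We choose it so that the measure with density
$\Re p$ is obtained from Lebesgue measure by moving mass over distances $O(t)$.
The large scales then make a bounded contribution to $\Im p$.

The paper is organized in the following way. Section~\ref{S_aux} collects the
classical estimates we need. In Section~\ref{S_geom} we study the two sides of a
quasicircle, and in Section~\ref{S_layers} we construct the layers and estimate
their Green functions. Theorem~\ref{TH_main} is proved in Section~\ref{S_main},
Theorem~\ref{TH_sharp} in Section~\ref{S_sharp}, and Theorems~\ref{TH_dec}
and~\ref{TH_chordal} in Section~\ref{S_other}.

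\section{Auxiliary statements}\label{S_aux}
The letters $C$ and $c$ stand for positive absolute constants, whose values may
change from line to line. The hyperbolic distance of curvature $-1$ in a simply
connected domain $W\ne\C$ is denoted by $d_W$. Harnack's inequality reads
$u(a)\le e^{d_W(a,b)}u(b)$ for non-negative harmonic functions $u$ in $W$. For a
compact interval $I\subset\R$ with midpoint $x$ and length $|I|>0$ we put
$z_I:=x+i|I|/2$.

\subsection{Distortion under quasiconformal maps}
The Hersch\,--\,Pfluger distortion theorem, see~\cite[\S II.3]{LV}, implies that a
$K$-q.c. homeomorphism $\Phi:W\to W'$ between simply connected hyperbolic domains
satisfies
\begin{equation}\label{EQ_HP}
d_{W'}\big(\Phi(a),\Phi(b)\big)\le K\big(d_W(a,b)+\log4\big).
\end{equation}
The next two lemmas are also well known. We give the proofs because the
dependence on $K$ matters.

\begin{lemma}\label{LM_qs}
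Let $\Phi$ be a $K$-q.c. automorphism of $\C$, let $T\ge1$, and let
$|a-x|\le T|b-x|$. Then $|\Phi(a)-\Phi(x)|\le(32T)^K|\Phi(b)-\Phi(x)|$.
\end{lemma}
\begin{proof}
We may assume that $b\ne x$ and that the annulus
$\{|\Phi(b)-\Phi(x)|<|z-\Phi(x)|<|\Phi(a)-\Phi(x)|\}$ is not empty. Its preimage
separates $\{x,b\}$ from $\{a,\infty\}$. By Teichm\"uller's module
theorem~\cite[Chapter~III]{Ahlfors}, the preimage has module at most
$\log\big(16(1+T)\big)$. So the logarithm of the ratio of the radii is at most
$K\log(32T)$.
\end{proof}

\begin{lemma}\label{LM_top}
Let $A$ be a $K$-q.c. automorphism of $\C$ with $A(\UH)=\UH$. Then:
\begin{itemize}
\item[(i)] $|A(z')-A(z)|\le96^K\Im A(z)$ whenever $z\in\UH$ and $|z'-z|\le3\Im z$;
\item[(ii)] $d_\UH\big(A(z_I),z_{A(I)}\big)\le CK$ for every compact interval $I$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), apply Lemma~\ref{LM_qs} with $x:=z$, $a:=z'$, $b:=A^{-1}(\Re A(z))\in\R$
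and $T:=3$. For (ii), note that (i) gives $|A(I)|\le2\cdot96^K\Im A(z_I)$, while by
Lemma~\ref{LM_qs} the point $A(z_I)$ lies within distance $32^K|A(I)|$ of an
end-point of $A(I)$.
\end{proof}

\subsection{Variation of the Riemann map}
Let $\UC:=\partial\UD$. For a regular Jordan curve $\gamma\in C^3(\UC,\C)$
surrounding the origin, let $\Omega_\gamma$ be its interior and let
$f_\gamma:\UD\to\Omega_\gamma$ be the conformal map with $f_\gamma(0)=0$,
$f_\gamma'(0)>0$. Let $G_\gamma:=-\log|f_\gamma^{-1}|$ be the Green function. We
need the following form of Hadamard's formula; compare~\cite[Proposition~3.1]{Gum}.

\begin{proposition}\label{PR_Had}
\begin{itemize}
\item[(i)] The functions $f_\gamma^{-1}\circ\gamma$ and $(f_\gamma^{-1})'\circ\gamma$,
and the restrictions of $f_\gamma^{-1}$ to compact subsets of $\Omega_\gamma$,
depend continuously on $\gamma\in C^3$ in the uniform norm.
\item[(ii)] Let $t\mapsto\gamma_t\in C^3(\UC,\C)$ be a $C^1$-family of such curves.
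Then $f_t:=f_{\gamma_t}$ is of class $C^1$ in $t$ and satisfies~\eqref{EQ_LK} with
a function $p$ which is holomorphic in $z\in\UD$ and jointly continuous for
$z\in\overline\UD$. Moreover, $\Im p(0,t)=0$ and
$\Re p(\cdot,t)=(\partial_tG_{\gamma_t})\circ f_t$. On $\gamma_t$, the derivative
$\partial_tG_{\gamma_t}$ equals $|\nabla G_{\gamma_t}|$ times the outward normal
velocity.
\end{itemize}
\end{proposition}
\begin{proof}
Fix $\gamma_0$. Apply a bounded linear extension operator to
$(\gamma-\gamma_0)\circ\gamma_0^{-1}$ and add the identity map. For $\gamma$ near
$\gamma_0$ this yields $C^3$-diffeomorphisms
$\Theta_\gamma:\overline{\Omega}_{\gamma_0}\to\overline\Omega_\gamma$, which are
affine in $\gamma$ and can be taken equal to the identity near~$0$.

Put $H_\gamma(z):=\log\big(z/f_\gamma^{-1}(z)\big)$, with $H_\gamma(0)\in\R$. Then
$\Re H_\gamma$ is harmonic with boundary values $\log|z|$. Hence
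$\Re H_\gamma\circ\Theta_\gamma$ solves an elliptic Dirichlet problem in the fixed
domain $\Omega_{\gamma_0}$, whose coefficients (in $C^{1/2}$) and boundary data (in
$C^{2,1/2}$) depend smoothly on $\gamma$. By Schauder
theory~\cite[Chapter~6]{GT} and smoothness of operator inversion, the solution
depends smoothly on $\gamma$ in $C^{2,1/2}(\overline\Omega_{\gamma_0})$.
Integrating the Cauchy\,--\,Riemann equations, we see that
$\gamma\mapsto H_\gamma\circ\Theta_\gamma\in C^2(\overline\Omega_{\gamma_0})$ is
smooth. This gives (i). It also gives (ii), with
$p(\cdot,t):=(\partial_tH_{\gamma_t})\circ f_t$, upon differentiating the
identities $f_t^{-1}\circ f_t=\id_\UD$ and $G_{\gamma_t}\circ\gamma_t=0$.
\end{proof}

\subsection{Some lemmas}
\begin{lemma}\label{LM_bdry}
Let $\lambda\ge2$ and let $w:\R\to(0,+\infty)$ be a $C^3$-function with $|w'|\le1$
and $w|w''|+w^2|w'''|\le\lambda$. Let $u$ be a positive harmonic function in
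$\Sigma:=\{\xi+i\eta:0<\eta<w(\xi)\}$ vanishing continuously on the graph of $w$.
Fix $\xi\in\R$ and write $w:=w(\xi)$, $m:=u(\xi+iw/2)$. Then
$w|\nabla u|\le\lambda^Cm$ on the segment $[\xi+iw/2,\,\xi+iw]$, and
$$
w|\nabla u(\xi+iw)|\ge\lambda^{-C}m,\qquad w^2|\nabla^2u(\xi+iw)|\le\lambda^Cm .
$$
\end{lemma}
\begin{proof}
By scaling we may assume that $w(\xi)=1$. Put $\zeta_0:=\xi+i$ and
$r:=1/(10\lambda)$. For $0<\tau\le1/2$, the point $\zeta_0-i\tau$ is at distance at
least $\tau/\sqrt2$ from $\partial\Sigma$. By Harnack's inequality, at this point
\begin{equation}\label{EQ_cork}
\tau^Cm\le u\le\tau^{-C}m,\qquad|\nabla u|\le Cu/\tau .
\end{equation}
Carleson's estimate for Lipschitz domains, see e.g.~\cite{JK}, gives $u\le Cm$ in
$\Sigma\cap\{|\zeta-\zeta_0|<1/4\}$. After dilation by $1/r$, the part of the graph
in $\{|\zeta-\zeta_0|<2r\}$ satisfies absolute $C^3$-bounds. So the boundary Schauder
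estimates and Hopf's lemma~\cite[Chapters~3 and~6]{GT} give
$$
r|\nabla u|+r^2|\nabla^2u|\le Cm\ \text{ in }\overline\Sigma\cap\{|\zeta-\zeta_0|\le r\},
\qquad r|\nabla u(\zeta_0)|\ge c\,u(\zeta_0-ir).
$$
It remains to use~\eqref{EQ_cork} for $\tau\in[r,1/2]$.
\end{proof}

\begin{lemma}\label{LM_conj}
Let $0<r\le R$ and let $q:\R\to\R$ be a $2\pi$-periodic $C^1$-function such that
$|q|\le a$, $|q'|\le a/r$, and $\big|\int_Iq\big|\le aR$ for every bounded interval
$I$. Then the conjugate function of $q$ is bounded by $Ca\big(1+\log(R/r)\big)$.
\end{lemma}
\begin{proof}
The conjugate function equals
$\frac1\pi\int_0^{\infty}\big(q(X-y)-q(X+y)\big)\frac{dy}y$. Use the bound for $q'$ on
$(0,r)$ and the bound for $q$ on $(r,R)$, and integrate by parts on $(R,+\infty)$.
\end{proof}

\section{The two sides of a quasicircle}\label{S_geom}
In Sections~\ref{S_geom}--\ref{S_main} we fix $f\in\clS(K)$ together with a $K$-q.c.
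extension $F:\C\to\C$, and we put $\kappa:=\sqrt K$. The letter $\Lambda$ stands for
a quantity of the form $e^{C\kappa}$, which may change from line to line. In
particular, $CK^C\le\Lambda$.

\subsection{Logarithmic coordinates}
Lift $F$ to a $K$-q.c. automorphism $\hat F$ of $\C$ with $e^{i\hat F(z)}=F(e^{iz})$.
Put $\alpha:=\hat F|_{\overline\UH}$ and $D:=\alpha(\UH)$. Let $g$ be a conformal map
of $\C\setminus\overline\UD$ onto $\C\setminus\overline{f(\UD)}$. Lift it to a
homeomorphism $\beta:\overline\UH\to\C\setminus D$, anticonformal in $\UH$, with
$e^{i\beta(\zeta)}=g(e^{i\bar\zeta})$. We write $\zeta=\xi+i\eta$ for the argument of
$\beta$. The maps $\alpha$ and $\beta$ commute with translation by $2\pi$, and so
does the increasing homeomorphism
$$
h:=\alpha^{-1}\circ\beta:\R\to\R .
$$
The map $\zeta\mapsto\overline{\hat F^{-1}(\beta(\zeta))}$, extended by reflection, is a
$K$-q.c. automorphism of $\C$ equal to $h$ on $\R$. Therefore Lemma~\ref{LM_qs}
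applies to $h$ and to $h^{-1}$.

By the factorization theorem for q.c. maps~\cite[\S I.4]{Lehto}, this automorphism
can be written as $A\circ B^{-1}$, where $A$ and $B$ are $\kappa$-q.c. automorphisms of
$\C$ that preserve $\UH$ and commute with conjugation. The formulas
\begin{equation}\label{EQ_Phi}
\Phi(z):=\alpha(A(z)),\qquad\Phi(\bar z):=\beta(B(z)),\qquad z\in\overline\UH,
\end{equation}
agree on $\R$ and define a $\kappa$-q.c. automorphism $\Phi$ of $\C$. Sharing the
dilatation equally between the two sides of a quasicircle is a known device,
see~\cite{Smirnov}. It is the source of the square root in Theorem~\ref{TH_main}.

\subsection{A depth function}
Fix once and for all a $C^\infty$-function $\theta\ge0$ supported in $[-1/2,1/2]$
with $\int\theta=1$. For $\zeta\in\UH$ and $b>0$ put
$J_b(\zeta):=[\xi-b\eta,\,\xi+b\eta]$. The following lemma, in the spirit of the
Beurling\,--\,Ahlfors extension~\cite{BA}, provides a smooth way to measure the
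distance from $\beta(\zeta)$ to $D$ in units of interior harmonic measure.

\begin{lemma}\label{LM_N}
There is a $C^\infty$-function $N:\UH\to\R$, $2\pi$-periodic in $\xi$, such that
\begin{itemize}
\item[N1.] $|h(J_1(\zeta))|\le e^{N(\zeta)}\le64\,|h(J_2(\zeta))|$;
\item[N2.] $N_\eta-|N_\xi|\ge1/(K\eta)$;
\item[N3.] $\eta^j|\nabla^jN|\le CK$ for $j=1,2,3$.
\end{itemize}
\end{lemma}
\begin{proof}
For compact intervals $J'\subset J$, Lemma~\ref{LM_qs} applied to $h^{-1}$ gives
$$
|J|\le2\big(32\,|h(J)|/|h(J')|\big)^K|J'|.
$$
Define
$$
n(J):=\sup_{J'\subset J}\log\frac{|h(J')|}{|J'|^{1/K}},\qquad
n^*(J):=n(J)+\frac1K\log|J| .
$$
Then $n$ is monotone under inclusion and $|h(J)|\le e^{n^*(J)}\le64|h(J)|$. Set
$$
N(\zeta):=\int_1^2\!\!\int_1^2n^*\big([\xi-a\eta,\,\xi+b\eta]\big)\,
\theta(a-\tfrac32)\,\theta(b-\tfrac32)\,da\,db .
$$
The intervals in this integral lie between $J_1(\zeta)$ and $J_2(\zeta)$, which
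gives~N1. They increase when $\zeta$ moves in either of the directions $\pm1+i$.
Hence $N-K^{-1}\log\eta$ does not decrease in these directions, which is~N2.

Taking the end-points of the interval as the variables of integration, we see
that $N$ is smooth. Its derivatives of order $j\in\{1,2,3\}$ are integrals of $n^*$
against kernels with zero mean and $L^1$-norm at most $C\eta^{-j}$. By
Lemma~\ref{LM_qs}, $|h(J_2(\zeta))|\le64^K|h(J_1(\zeta))|$. So $n^*$ oscillates by at
most $CK$ on the support of the kernels, and N3 follows.
\end{proof}

\subsection{Crossing the boundary}
In the next two lemmas $J=[\xi-\ell,\xi+\ell]$ is an arbitrary interval. Denote by
$$
\Tent(J):=\{\xi'+i\eta':\ \eta'\ge0,\ |\xi'-\xi|+2\eta'<\ell\}
$$
the triangle over $J$, and put $\Delta^+(x,r):=\{z\in\overline\UH:|z-x|<r\}$.

\begin{lemma}\label{LM_cross}
If a simply connected domain $W\ne\C$ contains $D\cup\beta(\Tent(J))$, then
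$$
d_W\big(\alpha(z_{h(J)}),\,\beta(\xi+i\ell/4)\big)\le C\kappa .
$$
\end{lemma}
\begin{proof}
Let $I:=B^{-1}(J)$, so that $A(I)=h(J)$. The domain $W_0:=D\cup\beta(\UH\cup J^\circ)$,
where $J^\circ$ is the interior of $J$, is the image under $\Phi$ of
$(\C\setminus\R)\cup I^\circ$. In the latter domain the distance between $z_I$ and
$\bar z_I$ is an absolute constant. By~\eqref{EQ_HP} and~\eqref{EQ_Phi}, the points
$\alpha(A(z_I))$ and $\beta(B(z_I))$ are at distance at most $C\kappa$ in $W_0$.
Applying Lemma~\ref{LM_top}(ii) to $A$ and $B$, we get
$$
d_{W_0}\big(\alpha(z_{h(J)}),\beta(z_J)\big)\le C\kappa .
$$
Now send $J^\circ$ to the positive semiaxis by a M\"obius automorphism of $\UH$,
divide all arguments by $8$, and apply the inverse automorphism. This is an
$8$-q.c. map of $\UH$ onto a circular segment lying in $\Tent(J)$. It fixes $J$
pointwise and takes $z_J$ to $\xi+ic\ell$. Conjugate it by $\beta$ and extend it by
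the identity on $D$. Since quasiarcs are removable, we obtain an $8$-q.c. map of
$W_0$ into $W$. By~\eqref{EQ_HP},
$d_W\big(\alpha(z_{h(J)}),\beta(\xi+ic\ell)\big)\le C\kappa$. Finally, the distance
between $\xi+ic\ell$ and $\xi+i\ell/4$ in the interior of $\Tent(J)$ is an absolute
constant.
\end{proof}

\begin{lemma}\label{LM_decay}
There is $\Lambda_1=e^{C\kappa}$ with the following property. Let $G\ge0$ be a
continuous subharmonic function in $\C$ which is harmonic in
$D\cup\beta(\Delta^+(\xi,\ell/2))$ and vanishes on $\beta([\xi+i\ell,\,\xi+2i\ell])$. If
$$
G\le S\quad\text{on}\quad
\alpha\big(\Delta^+(h(\xi),\Lambda_1|h(J)|)\big)\cup\beta\big(\Delta^+(\xi,3\ell)\big),
$$
then $G(\beta(\xi))\le(1-1/\Lambda_1)S$.
\end{lemma}
\begin{proof}
Let $y:=B^{-1}(\xi)$ and let $\Delta$ be the largest open disk centered at $y$ with
$B(\Delta)\subset\{|\zeta-\xi|<\ell/2\}$. Denote its radius by $r$. Since
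$B(y+r)\in J$, we have $|A(y+r)-A(y)|\le|h(J)|$. By Lemma~\ref{LM_qs}, $A(\Delta)$ lies
within distance $32^\kappa|h(J)|$ of $A(y)=h(\xi)$. So, provided
$\Lambda_1>32^\kappa$, the function $V:=S-G$ is non-negative and harmonic in
$\Phi(\Delta)$.

Put $z_1:=y+ir/2$. By maximality, the diameter of $B(\Delta)$ is at least $\ell/2$.
Hence Lemma~\ref{LM_top}(i) gives $\Im B(z_1)\ge\ell/\Lambda$. The function
$V\circ\beta$ is non-negative and superharmonic in the interior of
$\Delta^+(\xi,3\ell)$, and it equals $S$ on $[\xi+i\ell,\xi+2i\ell]$. Comparing it with
the harmonic measure of this segment, we get
$V(\beta(\zeta))\ge cS\Im\zeta/\ell$ in $\Delta^+(\xi,\ell/2)$. Therefore
$V(\Phi(\bar z_1))\ge S/\Lambda$. By~\eqref{EQ_HP} and Harnack's inequality in
$\Phi(\Delta)$, also $V(\beta(\xi))=V(\Phi(y))\ge S/\Lambda$.
\end{proof}

\section{Layers and their Green functions}\label{S_layers}

\subsection{Statements of results}
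We introduce a parameter
$$
L:=e^{C_1\kappa},
$$
where $C_1$ is a large absolute constant. {\it The constants $C$, $c$, and hence
$\Lambda$, never depend on $C_1$.} We will use finitely many inequalities such as
$\Lambda\le L$, $L^C\le e^L$ and $(32L^4)^KL\le e^L$. All of them hold for every
$K\ge1$ once $C_1$ is large enough; for the last one, note that $K\le(\log L)^2$. We
fix $C_1$ accordingly.

\begin{definition}
Let $t>0$. A continuous $2\pi$-periodic function $s:\R\to\R$ is called
{\it $t$-admissible} if
\begin{itemize}
\item[A1.] $t/L\le s\le Lt$;
\item[A2.] $|s(x)-s(x')|\le t/L^3$ whenever $|x-x'|\le e^Lt$.
\end{itemize}
\end{definition}

For a continuous $2\pi$-periodic function $v$ put
$$
\Av v(\zeta):=\int_\R v\big(h(\xi+a\eta)\big)\,\theta(a)\,da,\qquad\zeta\in\UH .
$$
The linear operator $\Av$ is continuous from the uniform norm to $C^\infty(\UH)$, and
\begin{equation}\label{EQ_M}
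\eta^j|\nabla^j\Av v(\zeta)|\le C\operatorname*{osc}_{h(J_1(\zeta))}v,\qquad j=1,2,3.
\end{equation}
In the rest of this section $s$ is $t$-admissible and
$$
\Psi:=N-\log\Av s .
$$

\begin{proposition}\label{PR_layer}
There is a positive $2\pi$-periodic $C^\infty$-function $w$ such that
$\Psi(\xi+i\eta)$ has the sign of $\eta-w(\xi)$. It satisfies $|w'|\le1$ and
$w|w''|+w^2|w'''|\le\Lambda$. On the graph of $w$,
\begin{equation}\label{EQ_Psi}
\Psi_\eta-|\Psi_\xi|\ge\frac1{2K\eta},\qquad\eta^j|\nabla^j\Psi|\le CK\quad(j=1,2,3).
\end{equation}
\end{proposition}

Write $\zeta(\xi):=\xi+iw(\xi)$, $J(\xi):=J_1(\zeta(\xi))$ and
$\sigma(\xi):=\Av s(\zeta(\xi))=e^{N(\zeta(\xi))}$. By N1, A1 and A2,
\begin{gather}
t/L\le\sigma(\xi)\le Lt,\qquad
|h(J(\xi))|\le\sigma(\xi)\le64\,\big|h\big(J_2(\zeta(\xi))\big)\big|,\label{EQ_sigma}\\
|s(x)-\sigma(\xi)|\le2\sigma(\xi)/L^2\quad\text{whenever }|x-h(\xi)|\le e^Lt.\label{EQ_slow}
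\end{gather}
Define the {\it layer} and the enlarged domains by
$$
\Sigma:=\{\xi+i\eta:0\le\eta<w(\xi)\},\qquad D_s:=D\cup\beta(\Sigma),\qquad
\Omega_s:=\{0\}\cup\exp(iD_s).
$$
Thus $\Omega_s$ is the interior of the $C^\infty$-smooth Jordan curve
$\gamma_s(e^{i\xi}):=g(e^{w(\xi)+i\xi})$. Let $\alpha_s:\overline\UH\to\overline D_s$ be
the lift of $f_{\gamma_s}$ for which $\Re(\alpha_s(z)-z)\to0$ as $\Im z\to+\infty$.

Let $G:=\Im\alpha_s^{-1}$ in $D_s$ and $G:=0$ elsewhere. This is the lift of the Green
function of $\Omega_s$; it is continuous and subharmonic in $\C$. Finally, put
$u:=G\circ\beta$ and
\begin{gather*}
X(\xi):=\alpha_s^{-1}\big(\beta(\zeta(\xi))\big),\qquad
\chi(x):=\Re\alpha_s^{-1}\big(\alpha(x+it)\big),\\
\rho(\xi):=\frac{|u_\eta(\zeta(\xi))|}{\sigma(\xi)\,\Psi_\eta(\zeta(\xi))},
\end{gather*}
where the derivatives of $u$ are taken from within $\Sigma$. Both $X$ and $\chi$
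commute with translation by $2\pi$, and $X$ is an increasing diffeomorphism of
$\R$. The function $\rho$ measures how the Green function on $\partial D_s$ responds
to a change of $s$, see~\eqref{EQ_dG} below.

\begin{proposition}\label{PR_Green}
The following assertions hold for all $x,\xi\in\R$:
\begin{itemize}
\item[(i)] $G(\alpha(x))\le\Lambda s(x)$ and
$\sigma(\xi)/\Lambda\le u\big(\xi+iw(\xi)/2\big)\le\Lambda\sigma(\xi)$;
\item[(ii)] $1/\Lambda\le\rho\le\Lambda$, \ $w|\rho'|\le\Lambda$, \ and \ $wX'\ge\sigma/\Lambda$;
\item[(iii)] $|\chi'|\le L^2$, \ and \ $|\chi(x)-X(\xi)|\le e^Lt$ whenever $x\in h(J(\xi))$.
\end{itemize}
\end{proposition}

\subsection{Proof of Proposition~\ref{PR_layer}}
By N1 and N2, on each vertical half-line $N$ increases from $-\infty$ to $+\infty$. By
A1, $\Psi<0$ where $e^N<t/L$, and $\Psi>0$ where $e^N>Lt$.

Suppose that $e^{N(\zeta)}\le Lt$. Then $|h(J_1(\zeta))|\le Lt$ by N1. Hence A1, A2
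and~\eqref{EQ_M} give
$$
\eta^j|\nabla^j\log\Av s(\zeta)|\le C/L^2\le1/(4K),\qquad j=1,2,3 .
$$
In view of N2 and N3, this proves~\eqref{EQ_Psi} on the whole set $\{e^N\le Lt\}$. So
$\Psi$ has exactly one zero on each vertical half-line, and this zero is simple.
The assertions about $w$ follow from the implicit function theorem, by
differentiating $\Psi(\xi+iw(\xi))=0$ three times. \qed

\subsection{Proof of Proposition~\ref{PR_Green}}
Denote by $\Po$ the Poisson integral in $\UH$ and put $\phi:=\alpha_s^{-1}\circ\alpha$.
The function $\phi(z)-z$ is bounded and continuous in $\overline\UH$. The function $u$
is bounded, continuous and subharmonic there. Hence
\begin{equation}\label{EQ_Poisson}
G(\alpha(z))=\Im\phi(z)=\Im z+\Po[G\circ\alpha](z),\qquad u\le\Po[G\circ\alpha\circ h].
\end{equation}
When $\xi$ is fixed, we abbreviate $w(\xi)$ and $\sigma(\xi)$ to $w$ and $\sigma$.

\Step{1}{For every $\xi\in\R$,}
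\begin{equation}\label{EQ_Ps}
\begin{aligned}
\Po[s]&\le(1+1/L)\,\sigma&&\text{in }\Delta^+(h(\xi),L^2t),\\
\Po[s\circ h]&\le(1+1/L)\,\sigma&&\text{in }\Delta^+(\xi,3w).
\end{aligned}
\end{equation}
Let $I_0:=\{x:|x-h(\xi)|\le e^Lt\}$. By~\eqref{EQ_slow}, $s\le(1+2/L^2)\sigma$ on $I_0$,
while $s\le L^2\sigma$ everywhere. By Lemma~\ref{LM_qs} and~\eqref{EQ_sigma},
$$
|h(\xi\pm L^4w)-h(\xi)|\le(32L^4)^KLt\le e^Lt .
$$
So the harmonic measure of $\R\setminus h^{-1}(I_0)$ at points of $\Delta^+(\xi,3w)$ is
at most $C/L^4$. That of $\R\setminus I_0$ at points of $\Delta^+(h(\xi),L^2t)$ is at
most $CL^2e^{-L}\le C/L^4$. Hence both Poisson integrals are bounded by
$(1+C/L^2)\sigma$, and~\eqref{EQ_Ps} follows.

\Step{2}{The upper estimates in {\rm(i)}.}
Let $a$ be the maximum of the periodic function $(G\circ\alpha)/s$ on $\R$, and
choose $\xi$ so that it is attained at $h(\xi)$. Since $|w'|\le1$, we have
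$\Delta^+(\xi,w/2)\subset\Sigma$. Moreover, $\Lambda_1|h(J(\xi))|\le\Lambda_1\sigma\le L^2t$.
By~\eqref{EQ_Poisson} and~\eqref{EQ_Ps}, Lemma~\ref{LM_decay} applies with $J:=J(\xi)$
and $S:=\Lambda_1\sigma+a(1+1/L)\sigma$. Together with~\eqref{EQ_slow} it gives
$$
a\Big(1-\frac2{L^2}\Big)\le\Big(1-\frac1{\Lambda_1}\Big)
\Big(\Lambda_1+a\Big(1+\frac1L\Big)\Big).
$$
Hence $a(1/\Lambda_1-3/L)\le\Lambda_1$. Since $L\ge6\Lambda_1$, we conclude that
$a\le2\Lambda_1^2$. Now~\eqref{EQ_Poisson} and~\eqref{EQ_Ps} give
$u(\xi+iw/2)\le2a\sigma\le\Lambda\sigma$ for every $\xi$.

\Step{3}{The lower estimate in {\rm(i)}.}
Fix $\xi$. We claim that there is an interval $J=[\xi-\ell,\xi+\ell]$ such that
\begin{equation}\label{EQ_J}
w\le\ell\le2w,\qquad\sigma/128\le|h(J)|\le\sigma,\qquad\Tent(J)\subset\Sigma .
\end{equation}
If $|h(J(\xi))|\ge\sigma/128$, take $J:=J(\xi)$ and use $|w'|\le1$. Otherwise,
by~\eqref{EQ_sigma}, we can choose $\ell\in(w,2w)$ with $|h(J)|=\sigma/128$. For
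$\zeta'\in\Tent(J)\cap\UH$ we then have $J_2(\zeta')\subset J$. So N1
and~\eqref{EQ_slow} give $e^{N(\zeta')}\le\sigma/2<\Av s(\zeta')$, that is,
$\zeta'\in\Sigma$. This proves~\eqref{EQ_J}.

The distance between $\xi+i\ell/4$ and $\xi+iw/2$ in the interior of $\Sigma$ is at most
$C$. Therefore Lemma~\ref{LM_cross} gives
\begin{equation}\label{EQ_dist}
d_{D_s}\big(\alpha(z_{h(J)}),\,\beta(\xi+iw/2)\big)\le C\kappa .
\end{equation}
By~\eqref{EQ_Poisson}, $G(\alpha(z_{h(J)}))\ge\Im z_{h(J)}\ge\sigma/256$. Harnack's
inequality completes the proof of (i).

\Step{4}{Proof of {\rm(ii)}.}
Apply Lemma~\ref{LM_bdry} with $\lambda:=\Lambda$. In view of (i), at the point
$\zeta(\xi)$ we have
$$
\sigma/\Lambda\le w|\nabla u|\le\Lambda\sigma,\qquad w^2|\nabla^2u|\le\Lambda\sigma .
$$
The gradient is normal to the graph, so $|u_\eta|\ge|\nabla u|/\sqrt2$ there.
Moreover, $w|\sigma'|\le\Lambda\sigma$ by N3. Together with~\eqref{EQ_Psi}, these
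inequalities give the estimates for $\rho$ and $\rho'$. Since $u$ is the imaginary part
of the anticonformal map $\alpha_s^{-1}\circ\beta$, we also have
$X'=|\nabla u|\sqrt{1+w'^2}\ge\sigma/(\Lambda w)$.

\Step{5}{Proof of {\rm(iii)}.}
By (i) and~\eqref{EQ_Poisson}, $0\le\Im(\phi(z)-z)\le\Lambda Lt$ in $\UH$. Hence
$|\phi'(x+it)-1|\le\Lambda L$, and so $|\chi'|\le L^2$.

Let $x\in h(J(\xi))$ and let $J$ be as in~\eqref{EQ_J}. Then $x\in h(J)$ and
$t/(128L)\le|h(J)|\le Lt$, so $d_\UH(x+it,z_{h(J)})\le C\log L$. Put
$Z:=\alpha_s^{-1}(\beta(\xi+iw/2))$. By~\eqref{EQ_dist} and the Schwarz\,--\,Pick lemma,
$d_\UH(\phi(x+it),Z)\le C\log L$. By (i), $\Im Z\le L^2t$. Hence
$|\phi(x+it)-Z|\le L^Ct$. On the other hand, integrating $|\nabla u|$ over
$[\xi+iw/2,\xi+iw]$ and using Lemma~\ref{LM_bdry}, we get
$|Z-X(\xi)|\le\Lambda\sigma\le L^2t$. Thus $|\chi(x)-X(\xi)|\le L^Ct\le e^Lt$. \qed

\section{Construction of the Loewner chain}\label{S_main}

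\subsection{Choice of the velocity}
Let $s$ be $t$-admissible. We keep the notation of Section~\ref{S_layers}, but we
use $X$ as the independent variable. Thus $\xi$, and with it $w$, $\zeta$ and $\rho$,
are regarded as functions of $X$. Put $R:=e^{2L}t$ and $\theta_R(y):=\theta(y/R)/R$,
and define
\begin{gather}
k(X,Y):=\int_\R\theta_R\big(\chi(h(\xi+aw))-Y\big)\,\theta(a)\,da,\qquad
m(Y):=\int_\R\rho\,k(X,Y)\,dX,\notag\\
v(x):=\int_\R\theta_R\big(\chi(x)-Y\big)\,\frac{dY}{m(Y)},\qquad
q(X):=\rho\cdot\Av v(\zeta).\label{EQ_v}
\end{gather}
The functions $m$, $v$ and $q$ are $2\pi$-periodic. We write $v=V(t,s)$.

\begin{lemma}\label{LM_v}
\begin{itemize}
\item[(i)] $1/L\le v\le L$ and $|v'|\le L^3/R$.
\item[(ii)] $1/L\le q\le L$, the mean value of $q$ is $1$, and the conjugate function
of $q$ is bounded by $L^2$.
\item[(iii)] With respect to the uniform norms, $V$ is continuous on the set of all
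pairs $(t,s)$ such that $t>0$ and $s$ is $t$-admissible.
\end{itemize}
\end{lemma}
\begin{proof}
Clearly $k\ge0$. By Proposition~\ref{PR_Green}(iii), $k(X,Y)=0$ for $|X-Y|>R$, and
$$
|k(X,Y)-\theta_R(X-Y)|\le Ce^Lt/R^2=Ce^{-L}/R .
$$
Hence $1/2\le\int k(X,Y)\,dX\le2$. By Proposition~\ref{PR_Green}(ii), the values of
$m$ lie in an interval $[1/\Lambda,\Lambda]$. The same is then true of $v$ and $q$.
Moreover, $|v'|\le\Lambda\sup|\chi'|/R\le L^3/R$. This proves (i) and the bounds
for~$q$.

By Fubini's theorem, for every bounded interval $I$,
$$
\int_Iq(X)\,dX=\int_\R\bigg(\frac1{m(Y)}\int_I\rho\,k(X,Y)\,dX\bigg)\,dY .
$$
The expression in parentheses lies in $[0,1]$. By the definition of $m$, it
coincides with the characteristic function of $I$ unless $Y$ is within distance $R$ of
an end-point of $I$. Therefore
$$
\Big|\int_I(q-1)\,dX\Big|\le4R .
$$
In particular, the mean value of $q$ is $1$. Next, by Proposition~\ref{PR_Green}(ii)
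and~\eqref{EQ_M}, $w|dq/d\xi|\le\Lambda$, and so
$|dq/dX|\le\Lambda/\sigma\le\Lambda L/t$. Apply Lemma~\ref{LM_conj} to $q-1$ with
$a:=\Lambda$ and $r:=t/L$. It bounds the conjugate function by
$C\Lambda\big(1+\log(Le^{2L})\big)\le L^2$. This proves~(ii).

By the continuity of $\Av$ and the implicit function theorem, $w$ and $\gamma_s$ depend
continuously on $s$ in the $C^3$-norm. By Proposition~\ref{PR_Had}(i), the functions
$X$, $X'$, $\rho$ and $\chi$ then depend continuously on $(t,s)$ in the uniform norm.
Now (iii) follows from~\eqref{EQ_v}.
\end{proof}

\subsection{Proof of Theorem~\ref{TH_main}}
We solve the equation $\partial s/\partial t=V(t,s)$ with zero initial value and show
that the domains $\Omega_{s(\cdot,t)}$ form the required chain.

\Step{1}{Existence of a solution.}
Consider the Fr\'echet space of continuous functions $s(x,t)$ on
$\R\times[0,+\infty)$ that are $2\pi$-periodic in $x$, with the topology of locally
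uniform convergence. Let $\mathcal K$ be the set of its elements such that
$s(\cdot,0)=0$ and
$$
\frac{t-\tau}L\le s(x,t)-s(x,\tau)\le L(t-\tau),\qquad
|s(x,t)-s(x',t)|\le2L^2e^{-L}\sqrt{t\,|x-x'|}
$$
whenever $0\le\tau\le t$ and $x,x'\in\R$. This set contains $s(x,t)=t$. It is convex,
and it is compact by the Arzel\`a\,--\,Ascoli theorem. Since
$2L^2e^{-L/2}\le L^{-3}$, the function $s(\cdot,t)$ is $t$-admissible for all
$s\in\mathcal K$ and all $t>0$.

For $s\in\mathcal K$ put $v_\tau:=V(\tau,s(\cdot,\tau))$ and
$$
(\mathcal Fs)(x,t):=\int_0^tv_\tau(x)\,d\tau .
$$
By Lemma~\ref{LM_v}(i), $1/L\le v_\tau\le L$ and
$$
|v_\tau(x)-v_\tau(x')|\le\min\Big\{L,\ \frac{L^3e^{-2L}|x-x'|}\tau\Big\}
\le L^2e^{-L}\sqrt{|x-x'|/\tau}.
$$
Hence $\mathcal F(\mathcal K)\subset\mathcal K$. By Lemma~\ref{LM_v}(iii) and dominated
convergence, $\mathcal F$ is continuous. The Schauder\,--\,Tychonoff theorem provides
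a fixed point $s$. For $t>0$ the map $t\mapsto s(\cdot,t)$ is of class $C^1$ in the
uniform norm, with derivative $v_t$.

\Step{2}{The Herglotz function.}
We indicate by the subscript $t$ the objects associated with $s(\cdot,t)$, and we
let $f_t$ be the normalized Riemann map onto $\Omega_t$. The function $\Psi$ and all
its derivatives in $\xi$ and $\eta$ are of class $C^1$ in $t>0$. By the implicit function
theorem, $t\mapsto w_t$ and $t\mapsto\gamma_t$ are $C^1$-maps into $C^3$, and
$$
\frac{\partial w_t}{\partial t}=\frac{\Av v_t}{\sigma_t\,\Psi_\eta}>0,
$$
where the right-hand side is evaluated on the graph of $w_t$. In particular, the
domains $\Omega_t$ increase. Differentiating $u_t(\xi+iw_t(\xi))=0$ and noting that
$\partial_\eta u_t<0$ on the graph, we obtain
\begin{equation}\label{EQ_dG}
(\partial_tG_t)\big(\beta(\zeta_t(\xi))\big)
=|\partial_\eta u_t|\,\frac{\partial w_t}{\partial t}
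=\rho_t\cdot\Av v_t(\zeta_t(\xi))=q_t(X_t(\xi)).
\end{equation}
So by Proposition~\ref{PR_Had}(ii), $(f_t)_{t>0}$ satisfies~\eqref{EQ_LK} with
$\Re p(e^{iX},t)=q_t(X)$ and $\Im p(0,t)=0$. By Lemma~\ref{LM_v}(ii),
$$
p(0,t)=1,\qquad1/L\le\Re p\le L,\qquad|\Im p|\le L^2 .
$$
Consequently,
$$
1-\Big|\frac{p-1}{p+1}\Big|^2=\frac{4\Re p}{|p+1|^2}\ge\frac1{3L^5}.
$$
This gives~\eqref{EQ_Becker} with $Q=12L^5\le e^{C_*\sqrt K}$, where $C_*:=5C_1+3$.

\Step{3}{The initial element.}
By~\eqref{EQ_sigma}, $|h(J_t(\xi))|\le Lt$. Since $h^{-1}$ is uniformly continuous,
$w_t\to0$ uniformly as $t\to0^+$. Hence
$\bigcap_{t>0}\overline\Omega_t=\overline{f(\UD)}$. As $f(\UD)$ is a Jordan domain,
Carath\'eodory's kernel theorem shows that $f_t\to f$ locally uniformly as $t\to0^+$.
Since $p(0,t)=1$, it follows that $f_t'(0)=e^t$. Thus, with $f_0:=f$, the family
$(f_t)_{t\ge0}$ is a classical Loewner chain with all the required properties. \qed

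\section{Sharpness of the estimate}\label{S_sharp}
For a classical Loewner chain, $t\mapsto f_t^{-1}(f_0(z))$ solves the
Loewner\,--\,Kufarev ODE $d\omega/dt=-\omega\,p(\omega,t)$. Hence
\begin{equation}\label{EQ_shrink}
\Re p\ge1/Q\quad\Longrightarrow\quad|f_t^{-1}\circ f_0|\le e^{-t/Q}\ \text{ in }\UD .
\end{equation}
So the boundary cannot stand still anywhere. We apply this to a domain that nearly
encloses a disk.

\begin{proof}[{\bf Proof of Theorem~\ref{TH_sharp}}]
Let $\mathcal A:=\{z:1<|z-2|<3\}$. The domain
$\mathcal A\setminus\{z:\Re z>2,\ |\Im z|\le1/4\}$ contains $\UD$ and is bounded by a
piecewise smooth Jordan curve without cusps. Hence it equals $\Phi_1(\UD)$ for a
$K_0$-q.c. automorphism $\Phi_1$ of $\C$ with $\Phi_1(0)=0$, where $K_0$ is an absolute
constant. For an integer $n\ge1$ define the $n$-q.c. map
$$
E_n(z):=4+(z-4)|z-4|^{n-1}\ \text{ if }|z-4|<1,\qquad E_n(z):=z\ \text{ otherwise},
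$$
and put $\Phi_n:=E_n\circ\Phi_1$ and $W_0:=\Phi_n(\UD)$. Then
$W_0\subset\mathcal A\setminus[3,5]$. Moreover, $W_0$ contains the half-annulus
$\mathcal A^-:=\{z\in\mathcal A:\Re z<2\}$ and the two points $4\pm i2^{-n}$.

Let $\psi$ be the normalized Riemann map onto $W_0$, and note that $\psi'(0)\ge1$.
Extending $\Phi_n^{-1}\circ\psi$ by reflection in $\UC$, we see that
$f:=\psi/\psi'(0)$ belongs to $\clS\big((nK_0)^2\big)$. Suppose that $f\in\clS^B(Q)$,
with Loewner chain $(f_t)$, and put $W_t:=\psi'(0)f_t(\UD)$.

Let $G_t$ be the Green function of $W_t$ with pole at $0$. Then $G_t-G_0$ is
non-negative and harmonic in $\mathcal A^-$, and it equals $t$ at the origin. Suppose
that $W_t$ contains the half-disk $\Pi:=\{z:|z-2|<3,\ \Re z<2\}$. Then on the inner
semicircle of $\partial\mathcal A^-$, where $G_0=0$, the difference $G_t-G_0$ is not less
than the Green function of $\Pi$. By the maximum principle, $t\ge t_*$ for an absolute
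constant $t_*>0$. So, fixing $t:=t_*/2$, we have $\Pi\not\subset W_t$.

By~\eqref{EQ_shrink} and Koebe's theorems, the distance from any point of $W_0$ to
$\partial W_t$ is at least
$$
\frac14\bigg(\frac{1-e^{-t/Q}}{1+e^{-t/Q}}\bigg)^{2}\ge\frac c{Q^2}.
$$
If $c/Q^2>2^{-n}$, then $W_t$ contains the segment joining the points $4\pm i2^{-n}$.
Together with a path in $W_0$, this segment forms a closed curve in
$\mathcal A\cap W_t$ that winds once around the point $2$. Since $W_t$ is simply
connected, it then contains $\{|z-2|\le1\}$ and hence $\Pi$, a contradiction. Thus
$Q\ge c\,2^{n/2}$.

For $K\ge K_0^2$ take $n$ to be the integer part of $\sqrt K/K_0$. For smaller $K$ the
assertion is trivial if $c_*$ is small enough.
\end{proof}

\section{Decreasing and chordal Loewner chains}\label{S_other}

\subsection{Proof of Theorem~\ref{TH_dec}}
Both implications use the change of parameter $t\mapsto T-t$ from~\cite{CDG}. Assume
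(ii). Put $\psi_t:=e^Tf_{T-t}$ for $t\le T$ and $\psi_t(z):=e^tz$ for $t>T$. Then
$(\psi_t)$ is a classical Loewner chain. Its Herglotz function equals $p(z,T-t)$ for
$t\le T$ and $1$ for $t>T$. By Theorem~\ref{TH_Becker},
$\varphi(\UD)=e^{-T}\psi_0(\UD)$ is a quasidisk. By~\eqref{EQ_shrink},
$|\varphi|=|\psi_T^{-1}\circ\psi_0|\le e^{-T/Q}$. This proves (i).

Assume (i). Then $e^T\varphi\in\clS(K)$ for some $K$. Let $(\psi_t)$ be the chain given by
Theorem~\ref{TH_main}, multiplied by $e^{-T}$. For a small $t_1>0$, the domain
$\psi_{t_1}(\UD)$ has $C^\infty$-smooth boundary and its closure lies in $\UD$. By the
Kellogg\,--\,Warschawski theorem~\cite[\S3.3]{PomBB}, a conformal map of a round annulus
onto $\UD\setminus\overline{\psi_{t_1}(\UD)}$ extends to a $C^\infty$-diffeomorphism of
the closures. The images of concentric circles form a smooth family of curves that
leads from $\partial\psi_{t_1}(\UD)$ to $\UC$ with positive normal velocity.

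By Proposition~\ref{PR_Had}(ii), the corresponding Riemann maps satisfy~\eqref{EQ_LK}
with a function $p$ that is continuous, with $\Re p>0$, on the product of
$\overline\UD$ and a compact interval. Reparametrize them so that the derivative at
the origin equals $e^{t-T}$, $t\in[t_1,T]$. This replaces $p$ by $p/p(0,\cdot)$, whose
values again form a compact subset of the right half-plane. Redefine $\psi_t$ for
$t\in[t_1,T]$ to be these maps. Then $\psi_0=\varphi$ and $\psi_T=\id_\UD$. The family
$f_t:=\psi_{T-t}$ solves~\eqref{EQ_dec} on $[0,T]$ with a Herglotz function
satisfying~\eqref{EQ_Becker}, and we extend this function by $1$ for $t>T$. \qed

\subsection{Proof of Theorem~\ref{TH_chordal}}
Let $Q:=e^{C_*\sqrt K}$. Let $F$ be a $K$-q.c. extension of $f$, with Beltrami
coefficient $\mu$. For an integer $n\ge1$ let $\mu_n$ be the $2\pi n$-periodic function
equal to $\mu$ in $\{|\Re z|<\pi n\}$. Let $F_n$ be the q.c. automorphism of $\C$ with
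Beltrami coefficient $\mu_n$ that agrees with $F$ at $0$ and $1$. Then $F_n$ is
conformal in $\UH$. Since $\mu_n\to\mu$ a.e., we have $F_n\to F$ locally uniformly.

By periodicity, $F_n(z+2\pi n)$ is an affine function of $F_n(z)$. This affine map has
no fixed points, so it is the translation by some $b_n\ne0$. Thus
$z\mapsto2\pi F_n(nz)/b_n$ commutes with translation by $2\pi$. It is therefore the
lift, under $z\mapsto e^{iz}$, of a $K$-q.c. automorphism of $\C$ that fixes $0$ and is
conformal in $\UD$. Up to a constant factor, Theorem~\ref{TH_main} applies to this
automorphism. Lifting the resulting chain, we get univalent functions $\alpha_{n,t}$ in
$\UH$ with
$$
\alpha_{n,0}(z)=2\pi F_n(nz)/b_n,\qquad
i\,\partial_t\alpha_{n,t}/\alpha_{n,t}'\in U(Q).
$$
The functions $f_{n,t}(z):=\frac{b_n}{2\pi}\,\alpha_{n,t/n}(z/n)$ then satisfy
$f_{n,0}=F_n|_\UH$ and $\partial_tf_{n,t}=-if_{n,t}'\,p_n$, where $p_n$ takes values in
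$U(Q)$.

For $\tau\le t$ we have $f_{n,\tau}=f_{n,t}\circ\varphi^n_{\tau,t}$, where
$\varphi^n_{\tau,t}$ is the flow of $d\omega/dt=ip_n(\omega,t)$. Along this flow $\Im\omega$
increases, $|d\omega/dt|\le Q$, and $|p_n'(\omega,t)|\le Q/\Im\omega$. So, for $t$ in a
bounded interval and all $n$, the points $\varphi^n_{0,t}(i)$ stay in a compact subset of
$\UH$ and $|\log(\varphi^n_{0,t})'(i)|\le Qt$. By Koebe's distortion theorem, $f_{n,t}$ and
$\log|f_{n,t}'|$ are locally bounded in $\UH\times[0,+\infty)$, uniformly in $n$. By the
equation, the $f_{n,t}$ are also locally Lipschitz in $t$, uniformly in~$n$.

Hence a subsequence converges locally uniformly to a locally Lipschitz family $(f_t)$
of univalent functions with $f_0=f$. Every subsequential limit of
$\varphi^n_{\tau,t}$ is a self-map of $\UH$, so the images $f_t(\UH)$ increase. Finally,
$p:=i\,\partial_tf_t/f_t'$ is the weak-$*$ limit of $p_n$ along the subsequence. Since
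$U(Q)$ is closed and convex, $p(\UH,t)\subset U(Q)$ for a.e. $t\ge0$. \qed

\end{document}
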